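\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\title{Holomorphic forms on Fourier--Mukai partners
\footnote{2020 Mathematics Subject Classification.
Primary: 14F08, 14D07, 14J32}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cla}[prop]{Claim}
\newtheorem*{mthm}{Main Theorem}

\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathbb V}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}

\begin{document}

\maketitle
\begin{abstract}\noindent
It is conjectured that smooth complex projective varieties with equivalent derived
categories have the same number of holomorphic $q$-forms for every $q$.
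We prove this in all dimensions, together with Popa's conjecture on non-vanishing loci,
unless one of the varieties is fibered by $K$-trivial varieties of dimension at least six
with reducible restricted holonomy. In particular, both conjectures hold for $n$-folds of
Kodaira dimension at least $n-5$, and for sixfolds whose canonical class is not
numerically trivial.
\end{abstract}

\section{Introduction}
For a smooth projective variety $X$ over $\C$, write $D(X)$ for the bounded derived
category of coherent sheaves. Two such varieties $X$ and $Y$ are \emph{D-equivalent},
or \emph{Fourier--Mukai (FM) partners}, if there is a $\C$-linear exact equivalence
$D(X)\to D(Y)$. A conjecture of Kontsevich and Orlov predicts that FM partners have the
same Hodge numbers. If $K_X$ or $-K_X$ is big, then $X$ and $Y$ are K-equivalent by
Kawamata \cite{Ka02}, and the conjecture follows by motivic integration. Uehara's rational
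elliptic surfaces \cite{Ue04} show that FM partners need not be K-equivalent, even when they
are birational, once a fibration with $K$-trivial fibers is present.

In this note we study the numbers $h^{0,q}(X)=\dim H^0(X,\Omega_X^q)$ in the presence of
such fibrations. We also consider the union $V^q(X)_0$ of the irreducible components through
the origin of
$$
\bigl\{\alpha\in\Pic^0(X)\bigm| H^q(X,\omega_X\otimes\alpha)\ne 0\bigr\}.
$$
Popa \cite{Po13} conjectured that $V^q(X)_0$ is a derived invariant.

By a \emph{Calabi--Yau fibration} on $X$ we mean a smooth projective surjective morphism
$X^\circ\to B^\circ$, defined on a dense open subset $X^\circ\subset X$, whose fibers $F$
are connected and satisfy $K_F\equiv 0$. The base or the fibers may be points.
We call $F$ \emph{decomposable} if it has a finite \'etale cover which is an abelian variety
or a product of two varieties of positive dimension. Our result is:

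\begin{mthm}
Let $X$ and $Y$ be D-equivalent smooth projective varieties of dimension $n$.
\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item
Assume that no Calabi--Yau fibration on $X$ or on $Y$ has a decomposable fiber of
dimension at least $6$. Then
$$
h^{0,q}(X)=h^{0,q}(Y)\quad\text{and}\quad V^q(X)_0\cong V^q(Y)_0
\qquad\text{for all }q.
$$
In particular, $\chi(\OO_X)=\chi(\OO_Y)$.
\item
The same conclusion holds, with no assumption on $Y$, if every fiber of every Calabi--Yau
fibration on $X$ either has dimension at most $5$ or is a product of an abelian variety and
a holomorphic symplectic variety. As special cases, it holds if $\kappa(X,K_X)\ge n-5$, if
$\kappa(X,-K_X)\ge n-5$, or if $n=6$ and $K_X\not\equiv 0$.
\end{enumerate}
\end{mthm}
\noindent
If $K_F\equiv 0$, then $h^0(F,mK_F)\le 1$ for every integer $m$. Hence the pluricanonical
and plurianticanonical maps of $X$ contract the general fiber $F$ of a Calabi--Yau
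fibration, and $\dim F\le n-\kappa(X,\pm K_X)$. Moreover $\dim F=n$ only when
$K_X\equiv0$. So the special cases in (ii) follow from its first sentence.

We recall what was known. Popa and Schnell \cite{PS11} proved that $h^{0,1}$ is a derived
invariant. Antieau \cite{An26} used the signature of the Mukai pairing to settle the
Hodge numbers of fourfolds. By refining this argument, and by a new application of the
Hodge--Riemann relations, Abuaf obtained the following.
\begin{thm}[\cite{Ab26a} and \cite{Ab26b}]\label{known}
For smooth projective varieties of dimension $n$, the numbers $h^{0,q}$ with $q\le 2$ or
$q\ge n-2$ are derived invariants.
\end{thm}
\noindent
This covers every $q$ exactly when $n\le 5$. In higher dimension there are results for
irregular varieties (see also \cite{CLP23}), and results which require the image of some
line bundle to have non-zero rank \cite{Ab17}. For instance:
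\begin{thm}[\cite{CP19}]
The numbers $h^{0,q}$ are derived invariants of varieties of maximal Albanese dimension.
\end{thm}
\noindent
Main Theorem replaces the bound $n\le5$ by a bound on the dimension of the decomposable
$K$-trivial fibers. It needs no hypothesis on the irregularity or on the equivalence.

The proof begins by placing $X$ and $Y$ over a common base. We claim no novelty for this
step, which is in the spirit of \cite{Ka02}, \cite{To06} and \cite{LO}. The main point is
that the maps behind Theorem \ref{known}, applied to the fibers, extend to flat morphisms
of variations of Hodge structure. Koll\'ar's theorem then recovers the holomorphic forms on
$X$ and $Y$ with no information about the equivalence along the degenerate fibers.
Koll\'ar's decomposition is used in a related way, for the Albanese map, in \cite{CP19}.

Our result falls short of the full conjectures. Decomposable fibers of dimension at least
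$6$ remain untreated in general, beginning with $h^{0,3}$ of $K$-trivial sixfolds, and we
prove nothing about the interior of the Hodge diamond.

\paragraph{Notation and conventions.}
Varieties are irreducible and, unless stated otherwise, defined over $\C$. Numerical
equivalence is denoted by $\equiv$, and $i=\sqrt{-1}$. We identify $H^p(F,\OO_F)$ with
$H^{0,p}(F)\subset H^p(F,\C)$. A \emph{Hodge morphism} between variations of Hodge
structure of the same weight is a $\C$-linear map of local systems which preserves the
Hodge decomposition at every point. It need not be defined over $\Q$.


\section{The proof of Main Theorem}
We first collect the results that we use. Let $\Phi:D(X)\to D(Y)$ be an equivalence. By
Orlov's theorem \cite{Or03}, which holds over any field, $\Phi$ is the integral functor with
a kernel $P\in D(X\times Y)$, unique up to isomorphism. Let $Z$ be the support of $P$ with
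its reduced structure, and let $\pi_X:Z\to X$ and $\pi_Y:Z\to Y$ be the projections. The
kernel of $\Phi^{-1}$ has the same support. By Section 6.1 of \cite{Hu06}, the maps $\pi_X$
and $\pi_Y$ are surjective with connected fibers, and
\begin{equation}\label{numerical}
\pi_X^*K_X\cdot\Gamma=\pi_Y^*K_Y\cdot\Gamma
\qquad\text{for every complete curve }\Gamma\subset Z.
\end{equation}

Next let $F$ and $G$ be smooth projective varieties with $K_F\equiv0$ and $K_G\equiv0$. An
equivalence $D(F)\to D(G)$ induces, through the Mukai vector of its kernel, an isomorphism
$\varphi:H^*(F,\C)\to H^*(G,\C)$ defined over $\Q$. Put
$$
W_p(F)=\bigoplus_{k\ge0}H^{p+k,k}(F),
$$
and $v^\vee=\sum i^kv_k$ for $v=\sum v_k$ with $v_k\in H^k(F,\C)$.
By Propositions 5.39 and 5.44 of \cite{Hu06}, $\varphi$ preserves the difference of the two
Hodge indices, and
\begin{equation}\label{mukai}
\varphi(W_p(F))=W_p(G),\qquad
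\int_G\varphi(v)^\vee\cup\overline{\varphi(v)}=\int_Fv^\vee\cup\overline{v}.
\end{equation}

\begin{thm}[Theorem 1 and Proposition 2.1, \cite{Ab26b}]\label{abuaf}
Let $h$ be the first Chern class of an ample line bundle on $F$. The map
$$
\Theta:H^*(G,\C)\to H^*(F,\C),\qquad
\Theta(\beta)=e^{-ih}\cup\varphi^{-1}\bigl(\beta\cup\varphi(e^{ih})\bigr),
$$
restricts to a homomorphism of graded algebras $H^*(G,\OO_G)\to H^*(F,\OO_F)$, which is
bijective in degrees at most $2$.
\end{thm}

By the Beauville--Bogomolov theorem \cite{Be83}, $F$ has a finite \'etale cover which is a
product of an abelian variety and of simply connected factors. Each of the latter is
irreducible symplectic, or has trivial canonical bundle and no holomorphic forms of
intermediate degree. In particular $\omega_F$ is torsion, and it defines the
\emph{canonical cover} $\widehat F\to F$. An equivalence $D(F)\to D(G)$ lifts to an
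equivalence $D(\widehat F)\to D(\widehat G)$ commuting with the pull-back functors
(Section 7.3, \cite{Hu06}).

\begin{thm}[Theorem 2.1, \cite{Ko86a} and Theorems 2.6, 3.1, \cite{Ko86b}]\label{kollar}
Let $f:X'\to B$ be a surjective morphism of smooth projective varieties, of relative
dimension $d$.
\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item
The sheaves $R^jf_*\omega_{X'}$ are torsion free, and
$Rf_*\omega_{X'}\cong\bigoplus_jR^jf_*\omega_{X'}[-j]$.
\item
Suppose that $f$ is smooth over the complement $\iota:B^\circ\to B$ of a normal crossing
divisor, and put $\V=R^{d+j}f_*\C|_{B^\circ}$. Then $R^jf_*\omega_{X'/B}$ is isomorphic to
the intersection $S(\V)$ of $\iota_*\mathcal F^d(\V\otimes\OO_{B^\circ})$ with the upper
canonical extension of $\V\otimes\OO_{B^\circ}$. Here $\mathcal F$ is the Hodge filtration.
\end{enumerate}
\end{thm}
\noindent
The sheaf $S(\V)$ depends only on the local system $\V$ and on the subbundle
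$\mathcal F^d$. It is additive in $\V$, and it vanishes if $\mathcal F^d=0$.

We now turn to Main Theorem.
\begin{proof}
We prove (i) and (ii) together, using two claims which are established afterwards.

\begin{cla}\label{fibration}
There are Calabi--Yau fibrations $f:X^\circ\to B^\circ$ on $X$ and $g:Y^\circ\to B^\circ$
on $Y$, over a common smooth base, and an object
$Q\in D(X^\circ\times_{B^\circ}Y^\circ)$ whose restriction over each $b\in B^\circ$ is the
kernel of an equivalence $D(f^{-1}(b))\to D(g^{-1}(b))$.
\end{cla}
\noindent
Choose a smooth projective compactification $B$ of $B^\circ$ with normal crossing boundary.
Extend the fibrations to morphisms $f:X'\to B$ and $g:Y'\to B$, where $X'\to X$ and
$Y'\to Y$ are birational morphisms from smooth projective varieties, with
$f^{-1}(B^\circ)=X^\circ$ and $g^{-1}(B^\circ)=Y^\circ$. Write
$$
\V_X^p=R^pf_*\C|_{B^\circ},\qquad \V_Y^p=R^pg_*\C|_{B^\circ}.
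$$
Fix $b\in B^\circ$, let $F$ and $G$ be the two fibers over $b$, and put $d=\dim F=\dim G$.
We call an integer $p$ with $0\le p\le d$ \emph{good} if, for some $m\ge1$, there is a Hodge
morphism between $(\V_X^p)^{\oplus m}$ and $(\V_Y^p)^{\oplus m}$, in either direction, which
is bijective on the components of type $(p,0)$ at $b$.

\begin{cla}\label{good}
The integer $p$ is good in each of the following cases.
\begin{enumerate}\renewcommand{\labelenumi}{(\alph{enumi})}
\item $p\le 2$.
\item $p\ge d-2$.
\item $h^{p,0}(F)=h^{p,0}(G)=0$.
\item The space $H^d(\widehat F,\OO_{\widehat F})$ is spanned by a product of classes of
degrees $1$ and $2$, or the same holds for $\widehat G$.
\end{enumerate}
\end{cla}
\noindent
Assume the two claims. We check first that every $p$ is good. If $d\le5$, this follows from
(a) and (b). So let $d\ge6$. Under the hypothesis of (ii), case (d) applies. Under the
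hypothesis of (i), the universal covers of $F$ and $G$ are projective and each consists of a
single Beauville--Bogomolov factor. If neither is symplectic, then (c) applies for $0<p<d$,
while $p=0$ and $p=d$ are good by (a) and (b).

Suppose that the universal cover of $F$, say, is irreducible symplectic of dimension $2l$,
with symplectic form $\sigma$. Let $N$ be the order of $\pi_1(\widehat F)$. This group
preserves $\sigma^l$, so it acts on $\sigma$ by a character whose order $k$ divides $l$.
Counting invariant forms, we find
$$
\frac lk+1=\chi(\OO_{\widehat F})=\frac{l+1}{N}\le\frac{l+1}{k}.
$$
Hence $k=1$. Thus $\sigma$ descends to $\widehat F$, and (d) applies.

Next we show that, for good $p$ and $j=d-p$,
\begin{equation}\label{images}
R^jf_*\omega_{X'}\cong R^jg_*\omega_{Y'}.
\end{equation}
By the hard Lefschetz theorem, an ample class on $X$ gives a flat isomorphism
$\V_X^p\to\V_X^{d+j}$ which shifts Hodge types by $(j,j)$. The same holds for $Y$.
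So we obtain a Hodge morphism $\psi:\V\to\V'$, where $\V$ and $\V'$ are
$(\V_X^{d+j})^{\oplus m}$ and $(\V_Y^{d+j})^{\oplus m}$ in some order, which is bijective on
$\mathcal F^d=H^{d,j}$ at $b$.

Each of $\V$ and $\V'$ carries a flat Hermitian form for which the Hodge decomposition is
orthogonal and which is definite on every Hodge component. Therefore
$$
\V=\ker\psi\oplus(\ker\psi)^\perp,\qquad \V'=\im\psi\oplus(\im\psi)^\perp
$$
as complex variations of Hodge structure, and $(\ker\psi)^\perp\cong\im\psi$. The summands
$\ker\psi$ and $(\im\psi)^\perp$ have $\mathcal F^d=0$ at $b$, hence everywhere. It follows
that $S(\V)\cong S(\V')$. By Theorem \ref{kollar} (ii), the sums of $m$ copies of the two
sides of \eqref{images} are isomorphic. The Krull--Schmidt theorem for coherent sheaves on
$B$ \cite{At56} gives \eqref{images}.

Since every $p$ is good, \eqref{images} holds for $0\le j\le d$, and both sides vanish for
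$j>d$ because they are torsion free. By Theorem \ref{kollar} (i), we have
$Rf_*\omega_{X'}\cong Rg_*\omega_{Y'}$. Thus
\begin{equation}\label{twisted}
h^q(X',\omega_{X'}\otimes f^*\gamma)=h^q(Y',\omega_{Y'}\otimes g^*\gamma)
\qquad\text{for all }q\text{ and all }\gamma\in\Pic^0(B).
\end{equation}
The numbers $h^{0,q}$ and the loci $V^q(\,\cdot\,)_0$ are birational invariants of smooth
projective varieties. Taking $\gamma=\OO_B$ and using Serre duality, we get
$h^{0,q}(X)=h^{0,q}(Y)$ for all $q$.

It remains to compare the non-vanishing loci. By \cite{GL91}, each irreducible component $A$
of $V^q(X')_0$ is an abelian subvariety of $\Pic^0(X')$. Let $\alpha\in A$ be a torsion
point. Some sheaf $R^jf_*(\omega_{X'}\otimes\alpha)$ is non-zero. It is torsion free, by
Theorem \ref{kollar} (i) applied to the \'etale cover defined by $\alpha$. By semicontinuity,
$H^j(F,\omega_F\otimes\alpha|_F)\ne0$.

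Let $T\times M\to F$ be a finite \'etale cover with $T$ abelian and $M$ simply connected.
The pull-back of $\alpha|_F$ belongs to $\Pic^0(T\times M)=\Pic^0(T)$ and has non-zero
cohomology, so it is trivial. The kernel of $\Pic^0(F)\to\Pic^0(T\times M)$ is finite, and
torsion points are dense in $A$. Hence the restriction $A\to\Pic^0(F)$ is zero.

A holomorphic $1$-form on $X'$ which restricts to zero on $F$ restricts to zero on every
fiber over $B^\circ$, and so it comes from $B$. Therefore $A\subset f^*\Pic^0(B)$. As
$f_*\OO_{X'}=\OO_B$, the map $f^*$ is injective. It thus identifies $V^q(X')_0$ with the
union of those abelian subvarieties of $\Pic^0(B)$ on which the left side of
\eqref{twisted} is nowhere zero. The same description holds for $Y'$, and we conclude that
$V^q(X)_0\cong V^q(Y)_0$.

Steps 1 and 2 below prove Claim \ref{fibration}, and Steps 3 to 5 prove Claim \ref{good}.

\paragraph{Step 1.}
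We construct $f$ and $g$. Apply Theorem \ref{campana} below to $Z$. We get a proper morphism
$f:X^\circ\to B^\circ$ whose fibers are equivalence classes for chains of the sets
$Z_y=\pi_X(\pi_Y^{-1}(y))$. After shrinking, $B^\circ$ is smooth and affine and $f$ is smooth
with connected fibers. So $\Gamma(X^\circ,\OO)=\Gamma(B^\circ,\OO)$.
Every $Z_y$ which meets $X^\circ$ is contained in $X^\circ$. Hence the open set
$Y^\circ=Y\setminus\pi_Y(\pi_X^{-1}(X\setminus X^\circ))$ satisfies
$$
Z^\circ:=\pi_X^{-1}(X^\circ)=\pi_Y^{-1}(Y^\circ).
$$

Let $P^\circ$ be the restriction of $P$ to $X^\circ\times Y^\circ$. The base change of
$\Phi$ to $X^\circ$ is a $\Gamma(X^\circ,\OO)$-linear equivalence
$D(X^\circ\times X)\to D(X^\circ\times Y)$. It sends the structure sheaf of the diagonal to
$P|_{X^\circ\times Y}$, whose support lies in $X^\circ\times Y^\circ$. So multiplication by
functions is an isomorphism $\Gamma(X^\circ,\OO)\to\End(P^\circ)$. The kernel $P$ also defines
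an equivalence from $D(Y)$ to $D(X)$, so the same holds for $Y^\circ$. We obtain isomorphisms
of $\C$-algebras
\begin{equation}\label{center}
\Gamma(B^\circ,\OO)=\Gamma(X^\circ,\OO)\cong\End(P^\circ)\cong\Gamma(Y^\circ,\OO),
\end{equation}
which define a morphism $g:Y^\circ\to B^\circ$.

For $a\in\Gamma(B^\circ,\OO)$, the function $f^*a-g^*a$ on $X^\circ\times Y^\circ$ acts as
zero on $P^\circ$, and so it vanishes on $Z^\circ$. Thus $f\circ\pi_X=g\circ\pi_Y$ on
$Z^\circ$. This morphism is proper and $Z^\circ\to Y^\circ$ is surjective, so $g$ is proper.
By \eqref{center}, $g$ is surjective with connected fibers. Shrinking $B^\circ$, we may assume
that $g$ is smooth.

Let $S\subset X$ be a closed set such that $K_X$ has degree zero on every curve in $S$. Every
curve in $\pi_Y(\pi_X^{-1}(S))$ is the image of a curve in $\pi_X^{-1}(S)$, so $K_Y$ has degree
zero on it by \eqref{numerical}. The same is true with $X$ and $Y$ exchanged. Start from a
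point $x\in X^\circ$ and apply the two operations alternately. We obtain an increasing
sequence of closed subsets of $X$, on each of which $K_X$ is numerically trivial, and their
union is the fiber of $f$ through $x$. Since $\C$ is uncountable, one of them is the whole
fiber. One more application gives the corresponding fiber of $g$. The fibers have trivial
normal bundle, so $f$ and $g$ are Calabi--Yau fibrations.

\paragraph{Step 2.}
We construct $Q$. The set $Z^\circ$ is proper over both $X^\circ$ and $Y^\circ$, and the
restrictions of the kernels of $\Phi$ and $\Phi^{-1}$ define mutually inverse equivalences
between $D(X^\circ)$ and $D(Y^\circ)$. By \eqref{center}, they are linear over
$\Gamma(B^\circ,\OO)$.

Let $K$ be the function field of $B^\circ$, and let $X_K$ and $Y_K$ be the generic fibers.
The category $D(X_K)$ is the Verdier quotient of $D(X^\circ)$ by the objects whose identity
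morphism is killed by a non-zero element of $\Gamma(B^\circ,\OO)$. Its morphism spaces are
those of $D(X^\circ)$ tensored with $K$. The same holds for $Y$. So we get a $K$-linear exact
equivalence $D(X_K)\to D(Y_K)$.

By Orlov's theorem over $K$, this equivalence and its inverse have kernels on
$X_K\times_KY_K$, whose two convolutions are isomorphic to the structure sheaves of the
diagonals. After shrinking $B^\circ$, the two kernels and the two isomorphisms extend over
$B^\circ$. Convolution commutes with restriction to the fibers, because $f$ and $g$ are smooth
and proper. This proves Claim \ref{fibration}.

\paragraph{Step 3.}
We prove (a) and (c) of Claim \ref{good}. In case (c) the zero morphism has the required
property.

The Mukai vectors of the restrictions of $Q$ to the fibers come from a single cohomology class
on $X^\circ\times_{B^\circ}Y^\circ$. Hence the cohomological transforms of the fibers form an
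isomorphism of local systems
$$
\varphi:\bigoplus_k\V_X^k\longrightarrow\bigoplus_k\V_Y^k.
$$
Ample line bundles on $X$ and $Y$ give flat sections $h$ of $\V_X^2$ and $h'$ of $\V_Y^2$.
The formula for $\Theta$ in Theorem \ref{abuaf} therefore defines a map of local systems. Let
$$
\Theta_p:\V_Y^p\longrightarrow\V_X^p
$$
be its component from degree $p$ to degree $p$. The classes $e^{-ih}$ and $\varphi(e^{ih})$ are
sums of classes of type $(k,k)$. So $\Theta$ preserves the difference of the Hodge indices,
and $\Theta_p$ is a Hodge morphism.

For $p\le2$, it is bijective on the components of type $(0,p)$ by Theorem \ref{abuaf}. The
map $v\mapsto\overline{\Theta_p(\overline v)}$ is then a Hodge morphism which is bijective on
the components of type $(p,0)$.

\paragraph{Step 4.}
We prove (b). For $p=d$ we have $W_d(F)=H^{d,0}(F)$, so the component $\V_X^d\to\V_Y^d$ of
$\varphi$ is the desired morphism.

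For $p=d-1$, the hard Lefschetz theorem gives
$W_p(F)=H^{p,0}(F)\oplus hH^{p,0}(F)$, and likewise for $G$. Define
$$
s(x,y)=x+hy,\qquad t(w)=\bigl(w_p,\ (h')^{-1}w_{p+2}\bigr),
$$
where $x,y\in\V_X^p$, $w_k$ is the component of $w$ in $\V_Y^k$, and $(h')^{-1}$ is the inverse
of the Lefschetz isomorphism $\V_Y^{d-1}\to\V_Y^{d+1}$. Then $t\circ\varphi\circ s$ is a Hodge
morphism $(\V_X^p)^{\oplus2}\to(\V_Y^p)^{\oplus2}$. By \eqref{mukai}, it is bijective in type
$(p,0)$.

For $p=d-2$, we put the signature argument of \cite{An26} and \cite{Ab26a} in a form which
works in families. Every $v\in W_p(F)$ can be written uniquely as
\begin{equation}\label{lefschetz}
v=x+(hy+u)+h^2z,
\end{equation}
with $x,y,z\in H^{p,0}(F)$ and $u\in H^{p+1,1}(F)$ primitive. Put
$\varepsilon=i^p(-1)^{p(p-1)/2}$. By the Hodge--Riemann relations, the Hermitian forms
$$
\langle x,z\rangle=\varepsilon\int_Fx\,\overline z\,h^2,\qquad
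\|u\|^2=-\varepsilon\int_Fu\,\overline u
$$
are positive definite. Since $v^\vee=i^p(x-hy-u+h^2z)$ and $hu=0$, we have
\begin{equation}\label{signature}
q_F(v):=\varepsilon i^{-p}\int_Fv^\vee\cup\overline v
=2\operatorname{Re}\langle x,z\rangle-\|y\|^2+\|u\|^2.
\end{equation}
There is a similar form $q_G$ on $W_p(G)$, and $q_G(\varphi(v))=q_F(v)$ by \eqref{mukai}.

Now define
$$
s(x,y)=x+hy-h^2x,\qquad
t(w)=\bigl(w_p-(h')^{-2}w_{p+4},\ (h')^{-2}(h'w_{p+2})\bigr),
$$
where $(h')^{-2}$ is the inverse of the Lefschetz isomorphism $\V_Y^{d-2}\to\V_Y^{d+2}$. Again
$t\circ\varphi\circ s$ is a Hodge morphism $(\V_X^p)^{\oplus2}\to(\V_Y^p)^{\oplus2}$.

In the coordinates \eqref{lefschetz} on $W_p(G)$, the map $t$ is $(x-z,y)$. So $q_G\ge0$ on the
kernel of $t$ in $W_p(G)$, by \eqref{signature}. On the other hand,
$$
q_G\bigl(\varphi(s(x,y))\bigr)=q_F\bigl(s(x,y)\bigr)=-2\|x\|^2-\|y\|^2<0
$$
for every non-zero $(x,y)\in H^{p,0}(F)^{\oplus2}$. Hence $t\circ\varphi\circ s$ is injective in
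type $(p,0)$, and $h^{p,0}(F)\le h^{p,0}(G)$. The same argument for $\varphi^{-1}$ gives the
opposite inequality, so the injection is a bijection.

\paragraph{Step 5.}
We prove (d), following an argument of \cite{Ab26b}. By symmetry we may assume the hypothesis
for $\widehat F$. Let $r(\lambda)$ be the component of $\varphi(e^{\lambda h})$ in
$H^0(G,\C)=\C$. It is a polynomial in $\lambda$. Lift the equivalence $\Psi:D(F)\to D(G)$ to
the canonical covers, and define $\widehat\varphi$, $\widehat\Theta$ and $\widehat r$ using the
pull-back $\widehat h$ of $h$.

For an integer $k$, choose $\xi_k\in K_0(F)\otimes\Q$ with Mukai vector $e^{kh}$. Then
$r(k)=\rk\Psi(\xi_k)$. The pull-back of $\xi_k$ to $\widehat F$ has Mukai vector
$e^{k\widehat h}$, and the lifted equivalence commutes with pull-back. So $r(k)=\widehat r(k)$
for all $k$, that is, $r=\widehat r$.

By the hypothesis and Theorem \ref{abuaf}, there is a product
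$\beta\in H^d(\widehat G,\OO_{\widehat G})$ of classes of degrees $1$ and $2$ with
$\widehat\Theta(\beta)\ne0$. In particular $\beta\ne0$, so $\widehat G$ satisfies the
hypothesis as well. For reasons of type,
$$
\beta\cup\widehat\varphi(e^{i\widehat h})=\widehat r(i)\beta .
$$
Since $\widehat\Theta(\beta)\ne0$, it follows that $r(i)=\widehat r(i)\ne0$.

Thus $\varphi(e^{ih})$ is invertible in the ring $H^*(G,\C)$, and $\Theta$ is injective. By
Theorem \ref{abuaf}, $\Theta_p$ is injective on $H^{0,p}(G)$ for every $p$. Exchanging $F$ and
$G$, we see that $h^{0,p}(F)=h^{0,p}(G)$. So $\Theta_p$ is bijective in type $(0,p)$, and we
conclude as in Step 3. Claim \ref{good}, and with it Main Theorem, is proved.
\end{proof}

\begin{thm}[\cite{Ca81} and Theorem IV.4.16, \cite{Ko96}]\label{campana}
Let $X$ and $Y$ be smooth projective varieties, and let $Z\subset X\times Y$ be a closed subset
which maps onto $X$ and whose fibers $Z_y\subset X$, $y\in Y$, are connected. Call two points
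of $X$ equivalent if they lie on a connected union of finitely many $Z_y$. Then there are a
dense open subset $X^\circ\subset X$ and a proper surjective morphism $X^\circ\to B^\circ$ onto
a variety, each fiber of which is an equivalence class.
\end{thm}


\end{document}
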